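\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,geometry}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\begin{document}

\title[Singular surfaces with given $p_g$]{The boundedness of singular canonically polarized surfaces with given $p_g$}
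\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

A minimal surface of general type with $p_g=0$ has $K^2\leq 9$. These surfaces therefore form finitely many families, and it makes sense to try to list them. Many of the known ones are built from a singular surface with ample canonical class. The subject of this article is whether the finiteness holds for the singular surfaces themselves.

The question arises in the work of Bauer and Pignatelli \cite{BP12}. They consider the quotients $X=(C_1\times C_2)/G$ of a product of two curves, and classify those whose minimal resolution $S$ is of general type with $p_g=0$ and $K_S^2>0$. Since $S$ need not be minimal, the theory of smooth surfaces bounds neither $-K_S^2$ nor the number of singular points of $X$. They relate this difficulty to Lang's conjecture on rational curves (see also \cite{BP16}). The same difficulty appears for quotients of the ball, and whenever one contracts rational curves on a surface.

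We work over $\CC$, in the following setting.

\begin{defin}
A normal projective variety $X$ is {\em canonically polarized} if $K_X$ is $\QQ$-Cartier and ample. For $0\leq\epsilon\leq 1$, it is {\em $\epsilon$-lc} if every exceptional divisor over $X$ has log discrepancy at least $\epsilon$. It is {\em log canonical} if it is $0$-lc.

For a smooth projective variety $Y$ we write $\vol(Y)$ for the volume of $K_Y$. For a surface of general type this is the $K^2$ of the minimal model, and for any other surface it is $0$.
\end{defin}

\begin{rem}
1) A surface is $\epsilon$-lc for some $\epsilon>0$ exactly when it has quotient singularities. Fixing $\epsilon$ restricts the type of the singular points, but not their number.

2) The resolution of a canonically polarized surface with quotient singularities need not be of general type. It may even be rational (cf. \cite{Kol} and example \ref{lines}).

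3) The orbifold Bogomolov-Miyaoka-Yau inequality (\cite{Miy}, \cite{KNS}) does not answer the question. If $X$ has a basket $\BB$ of cyclic quotient singularities, it reads, in the notation of \cite{BP12},
$$K_X^2\leq 9\chi(\hol_X)+\tfrac34\bigl(k(\BB)-e(\BB)\bigr).$$
Each point of type $\frac1b(1,1)$ contributes $\frac{(b-1)(b-5)}{b}$ to $k(\BB)-e(\BB)$. So the inequality gives no bound even for rational surfaces having only points of type $\frac16(1,1)$.
\end{rem}

Our first result is an inequality in which the number of singular points does not appear.

\begin{theo}\label{main}
Let $X$ be a canonically polarized log canonical surface and let $S\to X$ be its minimal resolution. Let $b\geq 3$ be an integer such that $E^2\geq -b$ for every irreducible exceptional curve $E$. Then
$$K_X^2\leq 25\,(b+1)^2\,\bigl(\vol(S)+17\bigr).$$
In particular, if $X$ is $\epsilon$-lc with $\epsilon>0$, then
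\begin{enumerate}
\item $K_X^2\leq 400\,(9p_g(S)+26)/\epsilon^2$;
\item $S$ is of general type as soon as $K_X^2>6800/\epsilon^2$.
\end{enumerate}
\end{theo}

The exponent of $\epsilon$ is optimal, already for rational surfaces. Alexeev \cite{Ale} proved that canonically polarized $\epsilon$-lc surfaces with {\em bounded} $K_X^2$ form a bounded family. Theorem \ref{main} supplies the bound on $K_X^2$, and we obtain the following.

\begin{cor}\label{bounded}
Fix $\epsilon>0$ and an integer $\chi_0\geq 1$. The canonically polarized $\epsilon$-lc surfaces $X$ which have $\chi(\hol_X)\leq\chi_0$, or whose resolution is not of general type, form a bounded family.

In particular, those with $p_g=0$, including all the rational ones, realize only finitely many topological types.
\end{cor}

Thus $\epsilon$-lc rational surfaces with $K_X$ ample are bounded, just as those with $-K_X$ ample are by \cite{Ale}.

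The main step of the proof works in every dimension. For $X$ canonically polarized, let
$$s(X):=\sup_{x}\ \inf_{C\ni x}\ \frac{K_X\cdot C}{\mult_xC}$$
be the generic Seshadri constant of $K_X$. Here $x$ runs over the smooth points and $C$ over the irreducible curves through $x$. We set
$$c_d:=\frac{(d-1)!}{(d+1)^{d-1}}.$$

\begin{theo}\label{anydim}
Let $X$ be a canonically polarized $\epsilon$-lc variety of dimension $d\geq 2$, with $0<\epsilon<1$, and let $Y$ be a resolution of $X$.
\begin{enumerate}
\item If $s(X)>\frac{d+1}{c_d}\left(\frac1\epsilon-1\right)$, then $Y$ is of general type.
\item If $s(X)\geq \frac{2(d+1)}{c_d\,\epsilon}$, then $\vol(Y)\geq \left(\frac{c_d\,\epsilon}{3}\right)^dK_X^d$.
\end{enumerate}
\end{theo}

The usual way to show that a singular variety is of general type is to count pluricanonical forms and to subtract the conditions imposed by each singularity. Theorem \ref{anydim} replaces this count by a condition at one smooth point. The order $1/\epsilon$ in (1) is optimal in each dimension.

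We now give some consequences for quotient surfaces. Recall that a product-quotient surface is the minimal resolution of $(C_1\times C_2)/G$, where the curves $C_i$ have genus at least $2$ and the finite group $G$ acts diagonally, and faithfully on each factor.

\begin{cor}\label{pq}
Fix $b$ and $\chi_0$. The product-quotient surfaces $S$ with $\chi(\hol_S)\leq\chi_0$, whose Hirzebruch-Jung strings have all entries at most $b$, form finitely many families.
\end{cor}

Nothing is assumed here about $K_S^2$, the Kodaira dimension, or the number and the length of the strings. For arithmetic quotients no bound on the singularities is needed. We say that a group acts {\em without reflections} if no nontrivial element fixes a divisor pointwise.

\begin{theo}\label{lattices}
Let $\Omega$ be the $2$-ball or the bidisk, and fix $\chi_0$. Consider the cocompact irreducible arithmetic lattices $\Gamma\subset\Aut(\Omega)$ acting without reflections. Up to conjugation, all but finitely many of them have the following property: the resolution $S$ of $\Omega/\Gamma$ is of general type and $\chi(\hol_S)>\chi_0$.

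In particular only finitely many of them give a surface with $p_g=0$.
\end{theo}

\begin{rem}
1) Theorem \ref{lattices} includes the non congruence lattices. For torsion free lattices it follows from Hirzebruch's proportionality and the finiteness of lattices of bounded covolume; this is the starting point of the classification of fake projective planes \cite{PY}. Finiteness results for particular series of modular groups with torsion can be found for instance in \cite{HZ} and \cite{HMY}.

2) The theorem fails if reflections are allowed, by Stover's examples \cite{Sto}. It also fails without cocompactness, by \cite{DS}.

3) A proof of Lang's conjecture on rational curves has recently been announced, as a consequence of work of OpenAI (see \cite{GHX}). We do not use it. It gives no information when $S$ is not of general type.
\end{rem}

The idea of the proofs is the following. If $s(X)$ is large, then $mK_X$ separates jets of order much larger than $m$ at a general point. The Wronskian of sections realizing these jets is again a pluricanonical form. Differentiation raises its weight without raising the order of its poles, so the poles along the exceptional divisors become small compared with the weight. On the other hand, functions coming from $X$ miss a definite proportion of the jets at a general point of an exceptional divisor. This forces the Wronskian to vanish there, and the vanishing outweighs the poles. It happens along all exceptional divisors at once, which is why their number plays no role.

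On smooth varieties, Wronskians were used by Etesse \cite{Ete} to deduce the positivity of $K_Y+\frac{d+1}{s}L$ from a lower bound $s$ on the Seshadri constants of $L$; see also \cite{Jet}. What we add is the vanishing along exceptional divisors, and its estimate in terms of the log discrepancy.

Section \ref{background} contains the Wronskian construction. In section \ref{local} we prove the local estimates and theorem \ref{anydim}. Section \ref{fibred} treats the surfaces with large $K_X^2$ and small $s(X)$, and completes the proof of theorem \ref{main}. Quotients are the subject of section \ref{quotients}. The last section discusses sharpness and what remains open.

\section{Theoretical background}\label{background}

Let $X$ be a canonically polarized variety of dimension $d\geq2$. Let $\pi\colon Y\to X$ be a projective resolution, with exceptional prime divisors $E_i$. We write
$$P:=\pi^*K_X=K_Y+\Delta,\qquad \Delta=\sum a_iE_i.$$
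The log discrepancy of $E_i$ is $1-a_i$. If $d=2$ we always take the minimal resolution, and call it $S$.

\begin{rem}\label{basic}
1) Let $X$ be a log canonical surface. Then $0\leq a_i\leq 1$, and each $E_i$ has arithmetic genus at most $1$ (\cite[4.1]{KM}). So $E_i^2\geq -b$ implies $K_SE_i\leq b$.

2) In the same situation,
$$0=PE_i\geq K_SE_i+a_iE_i^2\geq -2-(1-a_i)E_i^2.$$
Hence $-E_i^2\leq 2/\epsilon$ if $X$ is $\epsilon$-lc with $\epsilon>0$.

3) Let $0<\sigma<s(X)$. By Demailly's description of Seshadri constants (\cite[5.1.17]{Laz}), there is a smooth point of $X$ at which $|mK_X|$ separates jets of order $\lfloor m\sigma\rfloor$, for all sufficiently large and divisible $m$.
\end{rem}

\subsection{How to read the zeros of a Wronskian from the local rings}

\begin{defin}
For $y\in Y$ let $R_y\subset\hol_{Y,y}$ be the pull back of $\hol_{X,\pi(y)}$, and let
$$\delta_y(l):=\dim_\CC\ \hol_{Y,y}/(R_y+\mm_y^{l+1}).$$
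The {\em defect} of $y$ is
$$\delta_y:=\liminf_{l\to\infty}\ \delta_y(l)\Big/\binom{l+d}{d}.$$
\end{defin}

So $\delta_y$ is the asymptotic proportion of the jets at $y$ which do not come from $X$.

\begin{lemma}\label{mult}
Let $z_1,\ldots,z_d$ be local coordinates at $y$, let $r=\binom{k+d}{d}$, and let $f_1,\ldots,f_r\in R_y$. Then the determinant $W=\det(\partial^\alpha f_j)_{|\alpha|\leq k,\ 1\leq j\leq r}$ satisfies
$$\mult_yW\geq\sum_{l=0}^k\delta_y(l).$$
\end{lemma}

\begin{proof}
The argument is the one which computes the weight of a Weierstrass point. We may assume that the $f_j$ are linearly independent, and that they form a basis of their span $V$ adapted to the $\mm_y$-adic filtration. Let $o_j=\mult_yf_j$. The number of indices with $o_j\leq l$ is the dimension of the image of $V$ in $\hol_{Y,y}/\mm_y^{l+1}$, so it is at most $\binom{l+d}{d}-\delta_y(l)$. Therefore
$$\sum_jo_j\ \geq\ \sum_{l=0}^k\#\{j:o_j>l\}\ \geq\ \sum_{l=0}^k\left(r-\binom{l+d}{d}\right)+\sum_{l=0}^k\delta_y(l).$$
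The first sum on the right equals $\sum_{|\alpha|\leq k}|\alpha|$. Each term in the expansion of $W$ has multiplicity at least $\sum o_j-\sum|\alpha|$, and the claim follows.
\end{proof}

\begin{prop}\label{wronskian}
Let $w_i\geq0$ be real numbers such that $\delta_y\geq w_i$ for all $y$ in a nonempty open subset of $E_i$. Then
$$K_Y+\frac{d+1}{s(X)}\,P-\sum w_iE_i$$
is pseudoeffective.
\end{prop}

\begin{proof}
Fix $0<\sigma<s(X)$. For $m$ large and divisible set
$$k=\lfloor m\sigma\rfloor,\qquad r=\binom{k+d}{d},\qquad N=\binom{k+d}{d+1}=\frac{rk}{d+1}.$$
By remark \ref{basic}, 3), there are $r$ sections of $mK_X$ whose $k$-jets form a basis at some smooth point, hence at a general point.

The bundle $J^k(mP)$ of $k$-jets on $Y$ has rank $r$. It is filtered with quotients $S^l\Omega^1_Y\otimes\hol_Y(mP)$, $0\leq l\leq k$, so its determinant is $\hol_Y(NK_Y+rmP)$. The wedge product of the jets of our $r$ sections is a nonzero section of this line bundle. Call its divisor $D_m$, so that
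$$\frac1ND_m\sim_\QQ K_Y+\frac{(d+1)m}{k}\,P.$$

There are only countably many divisors $D_m$. So we can choose a smooth point $y$ of $E_i$, with $\delta_y\geq w_i$, which lies on no component of any $D_m$ other than $E_i$. Trivialize $mK_X$ near $\pi(y)$. Our sections become elements of $R_y$, and a local equation of $D_m$ is the determinant of lemma \ref{mult}. Since $\sum_{l\leq k}\binom{l+d}{d}\geq N$, we get, for $m\to\infty$,
$$\ord_{E_i}D_m=\mult_yD_m\geq\sum_{l=0}^k\delta_y(l)\geq(w_i-o(1))\,N.$$
Thus $K_Y+\frac{d+1}{\sigma}P-\sum w_iE_i$ is a limit of effective classes. Now let $\sigma$ tend to $s(X)$.
\end{proof}

\subsection{A criterion for being of general type}

\begin{cor}\label{criterion}
In proposition \ref{wronskian}, assume that $w_i\geq\eta a_i$ for all $i$, where $\eta>\frac{d+1}{s(X)}$. Then $Y$ is of general type, and
$$\vol(Y)\geq\theta^dK_X^d,\qquad\text{where}\quad\theta=\frac{1}{1+\eta}\left(\eta-\frac{d+1}{s(X)}\right).$$
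\end{cor}

\begin{proof}
The class $K_Y+\frac{d+1}{s(X)}P-\eta\Delta$ is pseudoeffective. Since $\Delta=P-K_Y$, it equals $(1+\eta)(K_Y-\theta P)$. Hence $\vol(K_Y)\geq\vol(\theta P)=\theta^dK_X^d>0$.
\end{proof}

\section{The defect along an exceptional divisor}\label{local}

For surfaces the defect can be estimated by a direct count.

\begin{lemma}\label{localsurface}
Let $d=2$ and let $E$ be an irreducible exceptional curve with $E^2\geq-b$. Then $\delta_y\geq\frac1{b+1}$ at every smooth point $y$ of $E$.
\end{lemma}

\begin{proof}
Let $I_j=\{f\in R_y:\ord_Ef\geq j\}$. The elements of $R_y$ are regular in a neighbourhood of the whole curve $E$. So $I_j/I_{j+1}$ embeds in $H^0(E,\hol_E(-jE))$, which has dimension at most $bj+1$.

Let $z$ be a local equation of $E$ and let $J=\lfloor l/(b+1)\rfloor$. The ring $\hol_{S,y}/((z^{J+1})+\mm_y^{l+1})$ has dimension $\sum_{j=0}^J(l+1-j)$. The image of $R_y$ in it is a quotient of $R_y/I_{J+1}$, so it has dimension at most $\sum_{j=0}^J(bj+1)$. Therefore
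$$\delta_y(l)\geq\sum_{j=0}^J\bigl(l-(b+1)j\bigr)\geq\frac{l^2}{2(b+1)}.$$
Dividing by $\binom{l+2}{2}$ gives the claim.
\end{proof}

In higher dimension we count leading monomials, as in the theory of Okounkov bodies, and then use a vanishing theorem. For an effective $\QQ$-divisor $B$ on a smooth variety, $\JJ(B)$ denotes its multiplier ideal, and $B$ is called {\em klt} where $\JJ(B)$ is trivial. We need the following standard facts.

\begin{rem}\label{multiplier}
a) Let $|V|$ be a linear system and $0<t<1$. Suppose that for each point there is a $D\in|V|$ with $B+tD$ klt at that point. Then $B+tD$ is klt everywhere for general $D\in|V|$ (the Koll\'ar-Bertini theorem, \cite[4.8]{Kol97}).

b) Being klt is an open condition in a family of divisors on a smooth projective variety (\cite[9.5.D]{Laz}).

c) If $G$ is a smooth hypersurface not contained in the support of $B$, and $B|_G$ is klt, then $B$ is klt near $G$ (\cite[9.5.1]{Laz}).

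d) In dimension $d$, if $\mult_yB\geq d+1$ then $\JJ(B)_y\subset\mm_y^2$ (\cite[9.3.2]{Laz}).

e) Let $\pi\colon Y\to X$ be projective and birational, and let $M$ be a Cartier divisor with $M-K_Y-B$ nef over $X$. Then $R^1\pi_*(\hol_Y(M)\otimes\JJ(B))=0$ (relative Nadel vanishing, \cite[9.1.22 and 9.4.1]{Laz}).
\end{rem}

\begin{prop}\label{localgeneral}
Let $E$ be an exceptional prime divisor whose coefficient $a$ in $\Delta$ satisfies $0\leq a<1$. Let $y$ be a smooth point of $E$ lying on no other exceptional divisor. Then
$$\delta_y\geq c_d\,(1-a).$$
\end{prop}

\begin{proof}
Choose local coordinates $z_1,\ldots,z_d$ at $y$ with $E=\{z_1=0\}$. For $0\neq f\in R_y$ let $\bar f$ be the homogeneous part of lowest degree of $f$. Let $\nu(f)\in\NN^d$ be the lexicographically smallest exponent occurring in $\bar f$. Then $\nu(fg)=\nu(f)+\nu(g)$, and $\delta_y(l)$ is the number of exponents $\alpha$ with $|\alpha|\leq l$ which are not values of $\nu$.

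Set $A_1=1-a$ and $A_2=\cdots=A_d=1$. In the simplex $T=\{u\in\RR_{\geq0}^d:\sum u_j=1\}$ consider the following neighbourhoods of the vertices:
$$U_i=\{u\in T:\ (d+1)\,u_j<A_j\ \text{ for all } j\neq i\}.$$
In the coordinates $(u_j)_{j\neq i}$ the set $U_i$ is a box, and
$$\frac{\vol U_i}{\vol T}=\frac{(d-1)!}{(d+1)^{d-1}}\prod_{j\neq i}A_j\geq c_d\,(1-a).$$
This ratio is the asymptotic proportion of the exponents $\alpha$ with $\alpha/|\alpha|\in U_i$. So it suffices to show that, for some $i$, none of these exponents is a value of $\nu$.

Assume the contrary. Then there are $f_1,\ldots,f_d\in R_y$, with $\nu_i:=\nu(f_i)\neq0$, such that $\nu_i/|\nu_i|\in U_i$. Replacing them by powers, we may assume that they all have the same multiplicity $n>d+1$ at $y$. Set $t=(d+1)/n$.

\medskip
{\bf Step 1:} {\em there is an $f\in R_y$ of multiplicity $n$ at $y$ such that $aH+t\Div(\bar f)$ is klt on $\PP^{d-1}$, where $H=\{z_1=0\}$.}

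On the chart $\{z_i\neq0\}$ the divisor $aH+t\Div(z^{\nu_i})$ has normal crossings. Its coefficients there are smaller than $1$, by the definition of $U_i$. By remark \ref{multiplier}, a), the divisor $aH+t\Div(g)$ is klt for a general linear combination $g=\sum\gamma_iz^{\nu_i}$.

Choose integer weights $p_1\gg\cdots\gg p_d>0$ such that, for each $i$, the exponent $\nu_i$ is the only one of minimal weight in $\bar f_i$. The forms
$$g_\tau(z)=\sum_i\gamma_i\,\tau^{-p\cdot\nu_i}\,\bar f_i(\tau^{p_1}z_1,\ldots,\tau^{p_d}z_d)$$
depend polynomially on $\tau$, and $g_0=g$. By b), for general $\tau\neq0$ the form $g_\tau$ is nonzero and $aH+t\Div(g_\tau)$ is klt. Take $f=\sum\gamma_i\tau^{-p\cdot\nu_i}f_i$. Its part of degree $n$ differs from $g_\tau$ by a diagonal change of coordinates, and such a change preserves $H$.

\medskip
{\bf Step 2:} {\em an isolated zero of a multiplier ideal.}

Let $X^0$ be an affine neighbourhood of $\pi(y)$ on which $f$ is regular, and let $Y^0=\pi^{-1}(X^0)$. Choose an effective integral exceptional divisor $M$, not passing through $y$, with $\Delta+M\geq0$. On $Y^0$ consider
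$$B=\Delta+M+t\Div(f).$$
Near $y$ we have $B=aE+t\Div(f)$. Blow up $y$. The strict transform of $B$ cuts the divisor $aH+t\Div(\bar f)$ on the exceptional $\PP^{d-1}$. By step 1 and c), the ideal $\JJ(B)$ is therefore trivial on a punctured neighbourhood of $y$. Moreover $\mult_yB\geq tn=d+1$, so $\JJ(B)_y\subset\mm_y^2$ by d).

\medskip
{\bf Step 3:} {\em the contradiction.}

The divisor $M-K_Y-B=-P-t\Div(f)$ is numerically trivial over $X^0$. So e) gives $H^1(Y^0,\hol(M)\otimes\JJ(B))=0$. Since $y$ is an isolated point of the scheme defined by $\JJ(B)$, the map
$$H^0(Y^0,\hol(M))\longrightarrow\hol_{Y,y}/\mm_y^2$$
is surjective. As $M$ is effective and exceptional and $X$ is normal, the space on the left is $H^0(X^0,\hol_X)$. Hence the differential of $\pi$ at $y$ is injective. This is impossible: since $\dim\pi(E)<\dim E$, every point of $E$ lies on a curve contracted by $\pi$.
\end{proof}

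\begin{proof}[Proof of theorem \ref{anydim}]
Set $w_i=c_d(1-a_i)$ if $a_i\geq0$, and $w_i=0$ otherwise. By proposition \ref{localgeneral}, these numbers satisfy the hypothesis of proposition \ref{wronskian}. Since $a_i\leq1-\epsilon$, we have $w_i\geq\eta a_i$ whenever $0<\eta\leq c_d\epsilon/(1-\epsilon)$.

Corollary \ref{criterion} with $\eta=c_d\epsilon/(1-\epsilon)$ gives (1). For (2) take $\eta=c_d\epsilon$. Then $\eta\leq\frac13$ and $\frac{d+1}{s(X)}\leq\frac\eta2$, so $\theta\geq\frac{\eta}{2(1+\eta)}\geq\frac\eta3$.
\end{proof}

\section{The exceptional case: fibred surfaces}\label{fibred}

In this section $X$, $S$ and $b$ are as in theorem \ref{main}, and $\chi=\chi(\hol_S)$.

Corollary \ref{criterion} says nothing about a surface with large $K_X^2$ and small $s(X)$. Such a surface is fibred, by an argument of Nakamaye \cite{Nak} and Hwang-Keum \cite{HK}. We repeat it because $P$ is only nef and big.

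\begin{lemma}\label{fibration}
Assume that $s(X)<\sigma_0$ and $P^2\geq2\sigma_0^2$. Then there is a morphism $f\colon S\to C$ onto a smooth curve, with connected fibres, whose general fibre $F$ satisfies $PF<\sigma_0$.
\end{lemma}

\begin{proof}
Through each point $y\in S\setminus\bigcup E_i$ there is an irreducible curve $F$ with $PF<\sigma_0m$, where $m=\mult_yF$. The pointed curves with a point of given multiplicity form countably many families. So, for $y$ very general, $(F,y)$ moves in such a family whose marked points are dense in $S$. By a theorem of Ein and Lazarsfeld (\cite[5.2.3]{Laz}), this implies $F^2\geq m(m-1)$. The index theorem gives
$$2\sigma_0^2F^2\leq P^2F^2\leq(PF)^2<\sigma_0^2m^2.$$
Hence $2m(m-1)\leq2F^2<m^2$, that is, $m=1$ and $F^2=0$. A family of irreducible curves of selfintersection zero covering a dense subset of $S$ consists of fibres of a fibration.
\end{proof}

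\begin{prop}\label{fibredbound}
Let $f\colon S\to C$ be a morphism onto a smooth curve, with connected fibres. Let $F$ be a general fibre, $g$ its genus, and $\sigma=PF$. Then one of the following holds:
\begin{itemize}
\item[i)] $P^2\leq2b\sigma$;
\item[ii)] $2\leq 2g-2\leq\sigma$ and $P^2\leq2\sigma\,(12\chi+6\sigma+b)$.
\end{itemize}
\end{prop}

\begin{proof}
Set $x_i=FE_i$ and $h=\Delta F=\sum a_ix_i\geq0$. Then $\sigma=2g-2+h$, and $\sigma>0$ because $K_X$ is ample. We distinguish two cases.

\medskip
\underline{$h\geq2g-2$.} Here $\sigma\leq2h$. Consider $D=F+\frac1b\sum x_iE_i$. Distinct curves $E_i$ have nonnegative intersection, and $E_i^2\geq-b$. Moreover $x_i^2\geq a_ix_i$. So
$$D^2\geq\frac2b\sum x_i^2-\frac1b\sum x_i^2\geq\frac hb\geq\frac{\sigma}{2b}.$$
Since $PD=\sigma$, the index theorem gives $P^2\leq\sigma^2/D^2\leq2b\sigma$.

\medskip
\underline{$h<2g-2$.} Here $g\geq2$ and $2g-2\leq\sigma$. Let $\beta$ be the genus of $C$. Let $\mu\colon S\to S_0$ be the contraction to the relatively minimal model, and let $\omega=\mu^*K_{S_0/C}$. By Arakelov's theorem $\omega$ is nef (\cite{Bea}). We have
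$$K_S\equiv\omega+(2\beta-2)F+Z,$$
with $Z$ effective and contracted by $\mu$.

The class $P-\frac{P^2}{2\sigma}F$ has selfintersection zero and positive intersection with $P$. So it lies in the closure of the positive cone, and it has nonnegative intersection with $\omega$. This means that
\begin{equation}\label{index}
P^2\leq2\sigma\,\frac{P\omega}{2g-2}.
\end{equation}
Write $P=K_S+\Delta_h+\Delta_v$, where $\Delta_v$ is the part of $\Delta$ contained in fibres. We estimate the three summands of $P\omega$.

First, $K_S\omega=\omega^2+(2\beta-2)(2g-2)$.

Second, let $E_i$ be a component of $\Delta_h$. Then $x_i\geq1$ and $ZE_i\geq0$. By remark \ref{basic}, 1), we get $\omega E_i\leq K_SE_i+2x_i\leq(b+2)x_i$. Hence
$$\Delta_h\omega\leq(b+2)h\leq(b+2)(2g-2).$$

Third, since $a_i\leq1$ and $\omega$ is nef, each fibre contributes at most $\omega F=2g-2$ to $\Delta_v\omega$. The $E_i$ have geometric genus at most $1$. So those lying over a smooth fibre of $S_0$ are contracted by $\mu$, and contribute nothing. Every other fibre of $S_0$ has Euler number larger than $2-2g$ (\cite[III.11]{BHPV}), so the number of these fibres is at most
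$$e_f:=e(S_0)-4(g-1)(\beta-1).$$
Thus $\Delta_v\omega\leq(2g-2)\,e_f$.

Noether's formula reads $\omega^2+e_f=12\chi-12(g-1)(\beta-1)$. Using $\omega^2\geq0$ we obtain
\begin{align*}
\frac{P\omega}{2g-2}&\leq\omega^2+e_f+2\beta+b\\
&=12\chi+12(g-1)+b-\beta\,\bigl(12(g-1)-2\bigr)\ \leq\ 12\chi+6\sigma+b.
\end{align*}
Together with (\ref{index}) this gives ii).
\end{proof}

\begin{lemma}\label{chi}
If $S$ has a fibration with general fibre $F$ of genus $g\geq2$, then $\chi\leq g+1+\frac12\vol(S)$.
\end{lemma}

\begin{proof}
If $S$ is of general type, Noether's inequality gives $\chi\leq3+\frac12\vol(S)$. If $\kappa(S)\leq0$, then $\chi\leq2$.

Let $\kappa(S)=1$. Let $\Phi$ be a fibre of the elliptic fibration and $\gamma$ the genus of its base. Since $g\geq2$, we have $F\Phi\geq1$. The canonical bundle formula gives
$$2g-2=K_SF\geq(2\gamma-2+\chi)\,F\Phi.$$
If $F\Phi=1$, then $\gamma=g$ and so $\chi\leq0$. If $F\Phi\geq2$, then $\chi-2\leq g-1$.
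\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Set $n=b+1\geq4$ and $v=\vol(S)$. We have to show that $P^2\leq n^2(25v+425)$.

Assume first that $s(X)\geq4n$. By lemma \ref{localsurface}, and since $a_i\leq1$, corollary \ref{criterion} applies with $w_i=\eta=1/n$. We get $\theta\geq\frac1{4(n+1)}\geq\frac1{5n}$, whence $P^2\leq25n^2v$.

Assume now that $s(X)<4n$. We may suppose that $P^2\geq32n^2$. Lemma \ref{fibration} then gives a fibration with $\sigma=PF<4n$. Since $2b\sigma<8n^2$, we are in case ii) of proposition \ref{fibredbound}. In particular $2\leq g\leq2n$, and lemma \ref{chi} gives $\chi\leq2n+1+v/2$. Therefore
$$P^2\leq8n\,(49n+11+6v)\leq n^2\,(414+12v).$$
This proves the inequality.

Finally let $X$ be $\epsilon$-lc. By remark \ref{basic}, 2), we can take $b=\max(3,\lfloor2/\epsilon\rfloor)$. Then $b+1\leq4/\epsilon$, and
\begin{equation}\label{eps}
K_X^2\leq400\,(\vol(S)+17)/\epsilon^2.
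\end{equation}
This gives (2). The Bogomolov-Miyaoka-Yau inequality implies $\vol(S)\leq9(p_g(S)+1)$, which gives (1).
\end{proof}

\begin{proof}[Proof of corollary \ref{bounded}]
Quotient singularities are rational, so $\chi(\hol_S)=\chi(\hol_X)$. In both cases of the statement we have $\vol(S)\leq9\chi_0$, and (\ref{eps}) bounds $K_X^2$. Canonically polarized $\epsilon$-lc surfaces with bounded $K_X^2$ form a bounded family by \cite{Ale}; this also follows from \cite[Theorem 3.1]{HMX13} and \cite[Theorems 1.3 and 1.6]{HMX14}. A bounded family contains only finitely many topological types.
\end{proof}

\section{Quotients of products of curves, of the bidisk and of the ball}\label{quotients}

\subsection{Product-quotient surfaces}

\begin{proof}[Proof of corollary \ref{pq}]
We may assume that $b\geq3$ and $\chi_0\geq1$. The group acts without reflections, so $X=(C_1\times C_2)/G$ is canonically polarized. Let $g_i$ be the genus of $C_i$. Theorem \ref{main} gives
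$$\frac{8(g_1-1)(g_2-1)}{|G|}=K_X^2\leq25\,(b+1)^2\,(9\chi_0+17).$$
By Hurwitz' bound $|G|\leq84(g_i-1)$, the left hand side is at least $|G|/882$. So $|G|$ is bounded, and then so are $g_1$ and $g_2$. Actions of finite groups on curves of bounded genus at least $2$ form finitely many families.
\end{proof}

\subsection{Arithmetic quotients}

Let $\Omega$ be a bounded symmetric domain, and let $\Gamma\subset\Aut(\Omega)$ be a cocompact lattice acting without reflections. Then $X=\Omega/\Gamma$ is canonically polarized. Its volume $K_X^d$ is the covolume of $\Gamma$, up to a factor depending only on $\Omega$.

\begin{lemma}\label{order}
If all elements of finite order in $\Gamma$ have order at most $n$, where $n\geq3$, then $X$ is $\frac2n$-lc. If moreover $d=2$, then
\begin{equation}\label{torsion}
K_X^2\leq25\,(n+1)^2\,(\vol(S)+17).
\end{equation}
\end{lemma}

\begin{proof}
Locally $X$ is $\CC^d/G$ for a finite subgroup $G\subset\Gamma$. An exceptional divisor $E$ over $\CC^d/G$ is dominated by an exceptional divisor $E'$ over $\CC^d$. The inertia group of $E'$ is cyclic, so its order $r$ is at most $n$. The log discrepancy of $E'$ is at least $2$, and it equals $r$ times that of $E$ (\cite[proof of 5.20]{KM}). This proves the first claim. The second follows from remark \ref{basic}, 2) and theorem \ref{main}.
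\end{proof}

\begin{proof}[Proof of theorem \ref{lattices}]
Below, $\lambda_1,\lambda_2,\lambda_3$ denote absolute constants. Let $\Gamma^0$ be the intersection of $\Gamma$ with the identity component of $\Aut(\Omega)$; it has index at most $2$ in $\Gamma$. It is an arithmetic subgroup of an absolutely simple adjoint group $\mathbf G$, of dimension $8$ or $3$, over a number field $k$. Since $\mathbf G$ is adjoint, $\Gamma^0$ is contained in $\mathbf G(k)$ (\cite[1.2]{BoPr}).

The degree of the field of definition is at most logarithmic in the covolume. See \cite[3.3 and 4.1]{Bel} for the ball and \cite[section 3]{BGLS} for the bidisk. So
$$[k:\QQ]\leq\lambda_1\log(2+K_X^2).$$

The group $\Gamma^0$ acts faithfully on the Lie algebra of $\mathbf G$, a $k$-vector space of dimension at most $8$. If a root of unity of order $e$ is an eigenvalue of one of its elements, then $\varphi(e)\leq8[k:\QQ]$. Hence $e\leq2\varphi(e)^2\leq128[k:\QQ]^2$. There are at most $8$ eigenvalues, so the elements of finite order of $\Gamma$ have order at most $\lambda_2[k:\QQ]^{16}$. Now (\ref{torsion}) gives
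$$K_X^2\leq\lambda_3\,\bigl(\log(2+K_X^2)\bigr)^{32}\,(\vol(S)+17).$$

Suppose that $S$ is not of general type, or that $\chi(\hol_S)\leq\chi_0$. Then $\vol(S)$ is bounded, and hence so is $K_X^2$. Up to conjugation there are only finitely many irreducible arithmetic lattices $\Gamma^0$ of bounded covolume (\cite{Wang} for the ball, \cite{Bor} for the bidisk). Each has finite index in its normalizer, so it arises from finitely many $\Gamma$.
\end{proof}

\subsection{Ball quotients of any dimension}

By theorem \ref{anydim}, one large embedded ball is enough to make a ball quotient of general type. Arithmeticity is not needed here.

\begin{cor}
Let $\Omega$ be the unit ball of $\CC^d$, $d\geq2$, and let $\Gamma$ and $n$ be as in lemma \ref{order}. Assume that $\{|z|<\rho\}$ maps injectively to $X=\Omega/\Gamma$, where $\frac{\rho^2}{1-\rho^2}\geq\frac{n}{2c_d}$. Then the resolutions of $X$ are of general type.
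\end{cor}

\begin{proof}
We use an estimate of Hwang and To \cite{HT}. The class of $K_X$ is represented by the positive form $-(d+1)\frac{i}{2\pi}\partial\bar\partial\log(1-|z|^2)$. Let $C$ be a curve through the image $x$ of the origin. By Stokes' theorem and Lelong's inequality,
$$K_X\cdot C\ \geq\ \frac{d+1}{1-\rho^2}\int_{C\cap\{|z|<\rho\}}\frac{i}{2\pi}\partial\bar\partial|z|^2\ \geq\ \frac{(d+1)\rho^2}{1-\rho^2}\,\mult_xC.$$
So $s(X)\geq\frac{d+1}{c_d}\cdot\frac n2$, and theorem \ref{anydim} applies with $\epsilon=2/n$.
\end{proof}

\section{Some remarks about sharpness}

We have not tried to optimize the constants. The following familiar construction shows that the dependence on $\epsilon$ cannot be improved.

\begin{example}\label{lines}
Let $b\geq5$. Let $S$ be the blow up of $\PP^2$ at all the intersection points of $b+2$ general lines. The strict transforms of the lines are disjoint $(-b)$-curves; call their sum $D$. Contracting them gives a rational surface $X$ with $b+2$ points of type $\frac1b(1,1)$. It is $\epsilon$-lc for $\epsilon=2/b$. If $H$ is the pull back of a line, then
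$$P=K_S+\left(1-\frac2b\right)D\equiv\frac{b-4}{2}\,H+\left(\frac12-\frac2b\right)D.$$
So $P$ is positive on every curve not contained in $D$, and
$$K_X^2=\frac{b-4}{2}\,PH=\frac{(b-4)^2(b+1)}{2b}.$$
Thus $K_X$ is ample, and $K_X^2$ is asymptotic to $2/\epsilon^2$. Hence the exponent in theorem \ref{main} is optimal, and corollary \ref{bounded} fails if $\epsilon$ is not fixed.

The same expression for $P$ shows that $s(X)\geq\frac{b-4}{2}=\frac1\epsilon-2$. The product of $X$ with $d-2$ curves of large genus is $\epsilon$-lc, canonically polarized and uniruled, and it satisfies the same inequality. So the order $1/\epsilon$ in theorem \ref{anydim}, (1) is optimal.
\end{example}

Our results leave three things undone.

First, corollary \ref{pq} needs a bound on the entries of the strings. So it does not by itself complete the classification begun in \cite{BP12}.

Second, (\ref{torsion}) and \cite{Wang} extend theorem \ref{lattices} to the non arithmetic lattices of the $2$-ball whose torsion has bounded order. We do not know whether this last condition can be dropped.

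Third, in dimension at least $3$ the volume of a uniruled canonically polarized $\epsilon$-lc variety is not bounded, as the products in example \ref{lines} show. One may still ask whether such a variety is covered by rational curves whose $K_X$-degree is bounded in terms of $d$ and $\epsilon$. For surfaces this follows from corollary \ref{bounded}. In higher dimension theorem \ref{anydim} bounds only the Seshadri constant.

\end{document}
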